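\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath,enumitem,hyperref}
\usepackage[margin=1.2in]{geometry}

\newcommand{\HH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\pp}{\mathfrak p}
\newcommand{\qq}{\mathfrak q}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\RR}{\mathbf R}
\newcommand{\CC}{\mathbf C}
\newcommand{\nub}{\operatorname{nub}}
\newcommand{\Aut}{\operatorname{Aut}}

\theoremstyle{definition}
\newtheorem{problem}{Problem}[section]
\theoremstyle{plain}
\newtheorem{thm}[problem]{Theorem}
\newtheorem{prop}[problem]{Proposition}
\newtheorem{cor}[problem]{Corollary}
\newtheorem{lem}[problem]{Lemma}

\title{Admissible representations, \\ cocompact parabolics and Euclidean buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A totally disconnected locally compact group is CCR if all its irreducible unitary representations are admissible. We prove that such a group, if compactly generated, has a finite index subgroup acting properly and cocompactly on a product of a Euclidean space, trees and Bruhat--Tits buildings. This is a non-discrete analogue of Thoma's theorem and a converse to Bernstein's admissibility theorem. It follows that the non-compact, compactly generated simple CCR groups are exactly the simple algebraic groups over local fields and the simple boundary-$2$-transitive groups of tree automorphisms.
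\end{abstract}

\section{Introduction}

Let $G$ be a totally disconnected locally compact (\textbf{tdlc}) group. A unitary representation $\pi$ of $G$ is \textbf{admissible} if the space $\pi^U$ of $U$-fixed vectors is finite-dimensional for every compact open subgroup $U$. A locally compact group is \textbf{CCR} if its $C^*$-algebra acts by compact operators in every irreducible representation. For tdlc groups, this means that all irreducible unitary representations are admissible. CCR groups are of type~I; see \cite{BH,Dix}.

\begin{problem}\label{prob}
Determine the compactly generated tdlc groups that are CCR.
\end{problem}

For discrete groups the answer is Thoma's theorem \cite{Tho}: they are the virtually abelian ones. There are two main families of non-discrete examples. Reductive groups over non-Archimedean local fields are CCR by Bernstein's theorem \cite{Ber}. Closed groups of tree automorphisms that are $2$-transitive on the set of ends are CCR by a recent theorem of Houdayer--Morando \cite{HM}, which settles a conjecture of Nebbia \cite{Neb}.

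The results in the opposite direction start from a given geometric action. Groups acting on trees are treated in \cite{Neb,HR,CKM}, and hyperbolic groups in \cite{CKM}. Caprace, Le Boudec and Matte Bon \cite{CLM} showed that the Neretin groups act freely on their Furstenberg boundary, and deduced that they are not of type~I. Their work raises the question of which simple groups do have a tame representation theory. Our main result says that the CCR property alone produces the geometry of the two known families.

\begin{thm}\label{thm:main}
Let $G$ be a compactly generated tdlc group that is CCR. Then an open subgroup $G^\circ$ of finite index acts continuously, properly and cocompactly by isometries on a product
$$\RR^k\times X_1\times\dots\times X_n \qquad (k,n\geq 0),$$
preserving each factor. It acts on $\RR^k$ by translations, and for each $i$ one of the following holds.
\begin{enumerate}[label=(\roman*)]
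\item $X_i$ is a thick locally finite tree, and $G^\circ$ is $2$-transitive on its ends.
\item $X_i$ is the Bruhat--Tits building of a simple algebraic group of rank at least $2$ over a non-Archimedean local field, and the image of $G^\circ$ in $\Aut(X_i)$ contains all root groups.
\end{enumerate}
\end{thm}

In particular $G$ is compactly presented, and it is compact-by-(virtually abelian) if it is amenable. Moreover $G$ has a cocompact amenable subgroup, as conjectured for all type~I groups in \cite{CKM}. Its Furstenberg boundary is thus homogeneous, in contrast with the situation of \cite{CLM}. For simple groups we obtain a complete answer to Problem~\ref{prob}.

\begin{cor}\label{cor:simple}
Let $G$ be a non-compact, compactly generated, topologically simple locally compact group. Then $G$ is CCR if and only if one of the following holds.
\begin{enumerate}[label=(\roman*)]
\item $G$ is the quotient of $\mathbf G(F)$ by its centre, where $\mathbf G$ is a simply connected, almost simple, isotropic algebraic group over a local field $F$.
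\item $G$ is a closed group of automorphisms of a thick locally finite tree, acting $2$-transitively on the ends.
\end{enumerate}
\end{cor}

The closest earlier statement of this kind is the indiscrete Bieberbach theorem of Caprace--Monod \cite{CM15}, together with its application to Gelfand pairs by Monod \cite{Mon}. There, a cocompact action on a CAT(0) space is part of the hypotheses.

The passage from representations to group structure is made by the next result. For $h\in G$, the \textbf{parabolic subgroup} $P_h$ consists of the elements $g$ for which $\{h^{-n}gh^n : n\geq 0\}$ is relatively compact.

\begin{thm}\label{thm:para}
Let $G$ be a compactly generated tdlc group that is CCR. Then $P_h$ is cocompact for every $h\in G$.
\end{thm}

In both theorems it suffices to assume admissibility of the irreducible representations that are \textbf{tempered}, i.e.\ weakly contained in the regular representation (Corollary~\ref{cor:PI}). On the other hand, CCR cannot be replaced by type~I, as the group $\QQ_p\rtimes\QQ_p^\times$ shows. We do not know whether this replacement is possible in Corollary~\ref{cor:simple}.

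Theorem~\ref{thm:para} is proved in Section~\ref{sec:para}. The link between polynomial identities and uniform bounds on $\dim\pi^U$ goes back to Kaplansky and Godement \cite{God}, and is also used in \cite{HM}. Here no uniform bound is given. We obtain identities instead from the fact that Hecke algebras are defined over $\ZZ$. They provide finitely supported central elements, to which an argument in the spirit of Mackey's irreducibility criterion applies. In Section~\ref{sec:levi} we find a parabolic subgroup whose Levi factor is compact-by-(virtually abelian). The buildings are constructed in Section~\ref{sec:build}.

\section{Preliminaries}

A compactly generated locally compact group is second countable modulo a compact normal subgroup. We may therefore assume that all groups are second countable. The CCR property passes to quotients and to open subgroups. If $G\to H$ is a continuous homomorphism of tdlc groups with dense image and $G$ is CCR, then so is $H$, since irreducible representations of $H$ remain irreducible on $G$.

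For $h$ in a tdlc group $G$, set
$$N_h=\{g : h^{-n}gh^n\to 1 \text{ as } n\to+\infty\},\qquad L_h=P_h\cap P_{h^{-1}}.$$
A compact open subgroup $U$ is \textbf{tidy} for $h$ if it minimizes $[U:U\cap hUh^{-1}]$. It is then tidy for all powers of $h$. We use the following facts from \cite{W94,W01,BW} without further reference.

\begin{enumerate}[label=(\alph*)]
\item $P_h$ is closed, $N_h$ is normal in $P_h$, and $P_h=N_hL_h$. The same holds inside every closed subgroup normalized by $h$.
\item The group $\nub(h)=\overline{N_h}\cap L_h$ is compact, and the tidy subgroups form a basis of neighbourhoods of it.
\item Let $U$ be tidy and $U_\pm=U\cap P_{h^{\pm1}}$. Then $U=U_-U_+$ and $h^{-1}U_+h\leq U_+$. The groups $h^nU_-h^{-n}$ decrease to $U\cap L_h$, and $[U:U\cap hUh^{-1}]=[U_-:hU_-h^{-1}]$. The group $U_{++}=\bigcup_n h^nU_+h^{-n}$ equals $N_h(U\cap L_h)$ and is open in $P_h$.
\end{enumerate}

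In particular, the sets $h^nUP_h/P_h$ shrink to the base point of $G/P_h$, and conjugation by $h$ has finite orbits on $P_h/U_{++}$.

We call $h$ \textbf{uniscalar} if it normalizes a compact open subgroup. In that case it normalizes all its tidy subgroups, the group $P_h=L_h$ is open, and $\nub(h)=\overline{N_h}$. A group is uniscalar if all its elements are. The next lemma is essentially contained in \cite{Mol}.

\begin{lem}\label{lem:path}
Let $U$ be tidy for $h$ and let $x\in UhU$. There is $w\in U$ such that $x^jU=wh^jU$ for all $j\geq0$.
\end{lem}

\begin{proof}
Suppose that $w\in U$ works for the exponents $0,\dots,j$. Then $x^{j+1}\in wh^jUhU=wh^jU_-hU$. The group $h^jU_-h^{-j}$ fixes the cosets $U,hU,\dots,h^jU$. Multiplying $w$ on the right by a suitable element of this group, we get an element that works up to $j+1$. We conclude by compactness.
\end{proof}

Given a compact open subgroup $U$, normalize the Haar measure so that $U$ has measure $1$. We denote by $\HH=\HH(G,U)$ the convolution algebra of compactly supported $U$-bi-invariant functions with \emph{rational} values. The modular function is rational, so $\HH$ is stable under the usual involution. It acts on $\pi^U$ for every unitary representation $\pi$. If $\pi$ is irreducible and $\pi^U\neq0$, this action is topologically irreducible.

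Finally, let $\mathrm{St}_{2d}$ be the standard polynomial in $2d$ variables. By the Amitsur--Levitzki theorem, it vanishes on $n\times n$ matrices if and only if $n\leq d$. By density, an irreducible $*$-algebra of operators on which it vanishes acts on a space of dimension at most $d$.

\section{The proof of Theorem \ref{thm:para}}\label{sec:para}

\subsection{Integrality and polynomial identities}

Let $\cA$ be a unital $*$-subalgebra of $\HH$ over $\QQ$. A proper two-sided ideal $\pp$ of $\cA$ is \textbf{positive} if $a^*a\in\pp$ implies $a\in\pp$. Then $\pp^*=\pp$, and $\cA/\pp$ is semiprime. We denote by $I_d$ the ideal of $\cA$ generated by the values of $\mathrm{St}_{2d}$.

\begin{lem}\label{lem:generic}
Let $\pp$ be a positive ideal. Let $J_1,J_2,\dots$ be ideals of $\cA$ such that $yJ_k\not\subseteq\pp$ for all $k$ and all $y\notin\pp$. Then some tempered irreducible representation of $G$ is non-zero on every $J_k$.
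\end{lem}

\begin{proof}
Let $\mathcal C$ be the $C^*$-algebra generated by $\HH$ in the regular representation. Call $a\in\HH$ \emph{integral} if $a$ and $a^*$ take integer values. The integral elements form a $*$-subring containing a positive multiple of each element of $\HH$. If $w\neq0$ is integral, then $\|ww^*\|\geq1$. Indeed, evaluation at the identity is a faithful state, and its value on $ww^*$ is an integer.

We define self-adjoint integral elements $y_k\notin\pp$, starting with $y_0=1$. Given $y_k$, choose an integral $q\in J_{k+1}$ with $y_kq\notin\pp$. By positivity, $y_k^{2j}q\in\pp$ implies $y_k^jq\in\pp$. Hence $y_k^Nq\notin\pp$ for all $N$. Choose $N$ with $4^{-N}\|q\|^2<1/2$, and set
$$y_{k+1}=y_k^Nqq^*y_k^N\in J_{k+1}\setminus\pp .$$
Then $\|y_k\|\geq1$ for all $k$. Moreover, if $y_k$ has norm less than $1/2$ in some quotient of $\mathcal C$, then so does $y_{k+1}$.

By Zorn's lemma, there is a closed ideal $\mathcal J$ of $\mathcal C$ that is maximal subject to $\|y_k+\mathcal J\|\geq1/2$ for all $k$. Modulo any strictly larger closed ideal, $y_k$ has norm less than $1/2$ for all large $k$. So $\mathcal J$ is not the intersection of two strictly larger closed ideals. It is thus prime, hence primitive since $\mathcal C$ is separable. The corresponding irreducible representation of $G$ kills no $y_k$.
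\end{proof}

\begin{cor}\label{cor:PI}
Suppose that all tempered irreducible representations of $G$ are admissible. Then for every positive ideal $\pp$ of $\cA$ there are $y\notin\pp$ and $d\geq1$ such that $yI_d\subseteq\pp$. Moreover $G$ is CCR.
\end{cor}

\begin{proof}
The first assertion follows from Lemma~\ref{lem:generic}, since an admissible representation kills some $I_d$. Let now $\pi$ be irreducible with $\pi^U\neq0$. Take $\cA=\HH$ and $\pp=\ker\pi$. The invariant subspace $\pi(I_d)\pi^U$ is killed by $\pi(y)\neq0$, so it is zero. Hence $\dim\pi^U\leq d$.
\end{proof}

\begin{prop}\label{prop:CH}
Let $G$ be CCR, let $\pp$ be a positive ideal of $\cA$ and let $\mu\in\cA$. There are $c_0,\dots,c_m\in\cA$, central modulo $\pp$, such that $c_m\notin\pp$ and $\sum_jc_j\mu^j\in\pp$.
\end{prop}

\begin{proof}
We use two classical results \cite[Ch.~1]{Row}. By Posner's theorem, a prime ring satisfying $\mathrm{St}_{2d}$ becomes a central simple algebra of degree at most $d$ after inverting its non-zero central elements. By Razmyslov's theorem, for each $n$ there is a multilinear polynomial $g_n(x_1,\dots,x_{n^2};z_1,\dots,z_l)$ over $\ZZ$, alternating in the $x_i$, whose values on $n\times n$ matrices are scalar and not all zero. It necessarily vanishes on smaller matrices.

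Let $R=\cA/\pp$, let $y,d$ be as in Corollary~\ref{cor:PI}, and let $I=RyR$. The prime ideals of $R$ have trivial intersection. A prime $\qq$ not containing $I$ contains the image of $I_d$. So $R/\qq$ localizes to a central simple algebra of degree $n(\qq)\leq d$, which is spanned over its centre by the image of $I$. Let $n$ be the largest of these degrees, and $m=n^2$. The values of $g_n$ on $I$ are central in every prime quotient of $R$, hence in $R$, and they are not all zero.

Choose $x_i,z_i\in I$ with $g_n(x;z)\neq0$. For a central variable $t$, write
$$g_n\big((t-\mu)x_1,\dots,(t-\mu)x_m;z\big)=\sum_{j=0}^mc_jt^j.$$
The $c_j$ are central and $c_m=g_n(x;z)$. Modulo a prime $\qq$ with $n(\qq)=n$, this polynomial is $c_m$ times the characteristic polynomial of left multiplication by $\mu$, because $g_n$ is alternating. Modulo any other prime it is zero. So $\sum_jc_j\mu^j=0$ in $R$ by the Cayley--Hamilton theorem.
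\end{proof}

\subsection{A transfer operator}\label{sec:transfer}

Fix $h\in G$ and a tidy subgroup $U$, and set $s=[U:U\cap hUh^{-1}]$. Let $V$ be a closed subgroup normalized by $h$ such that $V\cap U=U_+$ and $G/V$ carries a non-zero invariant Radon measure $\nu$. The group $U_{++}$ is an example, being a union of compact subgroups.

Define $\theta(gV)=hgh^{-1}V$. This map multiplies $\nu$ by a constant. Looking at the image of $UV/V=U_-V/V$, we see that the constant is $1/s$. For a compactly supported $U$-invariant function $f$ on $G/V$, set
$$(Df)(x)=s\int_Uf(\theta^{-1}(ux))\,du.$$
The operator $D$ preserves integrals. Up to a constant, it is the product of $T=1_{UhU}\in\HH$ with the right translation by $h$, and this translation commutes with $\HH$. We call a $U$-orbit $O'$ a \textbf{successor} of a $U$-orbit $O$ if it meets $\theta(O)$.

\begin{lem}\label{lem:succ}
\begin{enumerate}[label=(\roman*)]
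\item If $O'$ is a successor of $O$, then $\nu(O')\leq\nu(O)$, and equality implies $\theta(O)\subseteq O'$. The ratio $\nu(O')/\nu(O)$ takes finitely many values.
\item If $D^kf=f$ with $k\geq1$, then each orbit $O$ in the support of $f$ satisfies $\theta^n(O)\subseteq O$ for some $n\geq1$. If $k=1$, then $\theta$ maps the support of $f$ into itself.
\end{enumerate}
\end{lem}

\begin{proof}
Let $U'=U\cap hUh^{-1}$ and $x\in O'\cap\theta(O)$. Since $\theta(O)$ is an orbit of $hUh^{-1}$, we have
$$\nu(O')\leq s\,\nu(U'x)\leq s\,\nu(\theta(O))=\nu(O).$$
Equality forces $\theta(O)=U'x\subseteq O'$. Both $\nu(O')/\nu(U'x)$ and $\nu(\theta(O))/\nu(U'x)$ are quotients of two bounded indices. This proves (i).

Let $\Sigma$ be the finite set of orbits occurring in the supports of the functions $D^jf$. Each member of $\Sigma$ is a successor of a member of $\Sigma$, so it can be reached from a cycle in $\Sigma$. By (i), the measure is constant along a cycle, so an orbit on a cycle has only one successor. Hence $\Sigma$ is a union of cycles, and (ii) follows.
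\end{proof}

\begin{lem}\label{lem:periodic}
Let $V=U_{++}$. A compactly supported $U$-invariant function on $G/V$ is fixed by a positive power of $D$ if and only if it is supported in $UP_h/V$.
\end{lem}

\begin{proof}
Let $p\in P_h$. Since $N_h$ is normal in $P_h$, we have $U_+pV=(U\cap L_h)pV$. Hence $UpV=U_-pV$, and $\theta$ maps this orbit into $U\theta(pV)$. As $pV$ is $\theta$-periodic, the indicator function of $UpV$ is fixed by a power of $D$.

Conversely, let $gV$ lie in the support of a function fixed by a power of $D$. By Lemma~\ref{lem:succ}, there are $n\geq1$ and $x\in Uh^n$ with $g^{-1}xg\in h^nV$. Replacing $g$ by $gh^i$ for a large $i$, we may assume that $g^{-1}xg\in h^nU_+$. Then $g^{-1}x^jg\in h^{nj}U_+$ for all $j\geq0$. Lemma~\ref{lem:path} gives $w\in U$ with $x^j\in wh^{nj}U$. Therefore $h^{-nj}w^{-1}gh^{nj}\in UgU$ for all $j\geq 0$, and $w^{-1}g\in P_h$.
\end{proof}

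\begin{proof}[Proof of Theorem~\ref{thm:para}]
Let $V=U_{++}$. Let $S\supseteq U$ be a compact, symmetric, $U$-bi-invariant generating set, and put $\mu=1_S+1_S^*$. Set $Y_k=S^kP_h/V$. If $P_h$ is not cocompact, these sets increase strictly.

Let $\varepsilon$ be the indicator function of $UV/V$. In $L^2(G/V)$, let $\Pi_0$ be the operator of restriction to $Y_0$. For $k\geq1$, let $\Pi_k$ be the restriction to the complement of $Y_{k-1}$, and set
$$f_k=\Pi_0\,\mu^k\,\Pi_k\,\mu^k\varepsilon .$$
This function is $U$-invariant, with compact support contained in $Y_0$. It is non-zero, because $\langle f_k,\varepsilon\rangle=\|\Pi_k\mu^k\varepsilon\|^2>0$.

Let $\cA$ be the unital $*$-algebra generated by $T$ and $\mu$, and let $\omega$ be a free ultrafilter on the positive integers. The elements of $\cA$ that vanish on $\cA f_k$ for $\omega$-almost every $k$ form a positive ideal $\pp$. Let $c_0,\dots,c_m$ be given by Proposition~\ref{prop:CH}. Since $\cA$ is finitely generated, we can choose $k\geq m$ such that the following hold on $\cA f_k$: all $c_j$ and $c_j^*$ commute with $\cA$, the operator $c_m$ is non-zero, and $\sum_jc_j\mu^j=0$. In particular $c_mf_k\neq0$.

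By Lemma~\ref{lem:periodic}, a power of $D$ fixes $f_k$. It then fixes each $c_m^*c_jf_k$. By the same lemma, these functions are supported in $Y_0$. It follows that
$$\mu^kc_m^*c_mf_k=-\sum_{j<m}\mu^{k-m+j}c_m^*c_jf_k$$
is supported in $Y_{k-1}$. Therefore
$$\|c_mf_k\|^2=\langle c_m^*c_mf_k,f_k\rangle=\langle\Pi_k\mu^kc_m^*c_mf_k,\mu^k\varepsilon\rangle=0,$$
a contradiction.
\end{proof}

\section{Levi subgroups}\label{sec:levi}

\subsection{Heredity of the CCR property}

\begin{prop}\label{prop:levi}
Let $G$ be a tdlc group that is CCR, and let $h\in G$. Then $P_h/\overline{N_h}\cong L_h/\nub(h)$ is CCR.
\end{prop}

\begin{proof}
Write $P=P_h$. Let $\sigma$ be an irreducible unitary representation of $P$ that is trivial on $N_h$. As $U$ ranges over the tidy subgroups, the images of the groups $U_+$ form a basis of identity neighbourhoods in $P/\overline{N_h}$. So we fix a tidy $U$ and show that $\mathcal W=\sigma^{U_+}$ is finite-dimensional.

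For $p\in P$, let $b_p$ be the compression of $\sigma(p)$ to $\mathcal W$. These operators span a $*$-algebra acting irreducibly. Since $\mathcal W=\sigma^{U_{++}}$, the operator $b_h$ is unitary, we have $b_{ph}=b_pb_h$, and each $b_p$ commutes with a positive power of $b_h$.

Let $\rho=\mathrm{Ind}_P^G\sigma$. For $v\in\mathcal W$, let $f_v\in\rho^U$ be the function supported in $UP$ with $f_v(1)=v$. Fix $p\in P$ and let $g=ph^n$. For large $n$ we have $h^nU_-h^{-n}\subseteq(p^{-1}Up)(U\cap L_h)$, and hence $gUP=(U\cap gUg^{-1})P$. The function $\rho(g)f_v$ is supported in this set and is invariant under $U\cap gUg^{-1}$. Averaging it over $U$ gives
\begin{equation}\label{eq:ind}
\rho(1_{Uph^nU})f_v=\kappa\, f_{b_pb_h^nv},
\end{equation}
where $\kappa>0$ does not depend on $v$. For $p=1$ this holds for all $n\geq0$.

Decompose $\rho$ as a direct integral of irreducible representations $\pi$. Let $z_d$ be the projection onto the part where $\dim\pi^U\leq d$. These projections increase to $1$, so we may choose $d$ such that the map $J\colon v\mapsto z_df_v$ is non-zero. By \eqref{eq:ind}, its kernel is invariant under $b_pb_h^n$ for large $n$.

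The kernel is also invariant under $b_h^{-1}$. Indeed, $J$ intertwines $b_h$ with a multiple of $T$, and $T^d$ and $T^{d+1}$ have the same kernel in $z_d\rho^U$. So if $Jv=0$, then $T^{d+1}Jb_h^{-d-1}v=0$, which gives $Jb_h^{-1}v=0$.

By irreducibility, $J$ is injective. Given $p_1,\dots,p_{2d}\in P$, choose a large $n$ such that $b_h^n$ commutes with all $b_{p_i}$. By \eqref{eq:ind}, the polynomial $\mathrm{St}_{2d}$ vanishes at the operators $b_{p_i}b_h^n$, and hence at the $b_{p_i}$. Thus $\dim\mathcal W\leq d$.
\end{proof}

If in addition $G$ is compactly generated, then so are $P_h$ and $L_h$, by Theorem~\ref{thm:para}. The conclusion of that theorem then holds in $L_h$, and in every compactly generated open subgroup of $L_h$ containing $\nub(h)$.

\subsection{Uniscalar groups}

An element is \textbf{periodic} if it lies in a compact subgroup, or equivalently in a compact open one. The next proof adapts the trace argument of Burnside and Schur.

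\begin{lem}\label{lem:burnside}
A compactly generated tdlc group that is CCR and has a dense set of periodic elements is compact.
\end{lem}

\begin{proof}
The periodic elements of a tdlc group form a closed set \cite{W95}, so all elements are periodic. Each $f\in\HH$ is thus a finite sum of locally constant rational-valued functions, each supported in a compact open subgroup. In an admissible representation $\pi$, such a function acts as an element of the rational group algebra of a finite group. So the trace of $\pi(f)$ is an algebraic number. Applying this to the powers of $f$, we see that the eigenvalues of $\pi(f)$ are algebraic.

Let $\mu$ be as in the proof of Theorem~\ref{thm:para}. If the group is not compact, the supports of the powers of $\mu$ increase strictly, so $\QQ[\mu]$ is a polynomial ring. Apply Lemma~\ref{lem:generic} to $\pp=0$ and to all non-zero ideals of $\QQ[\mu]$. We obtain an irreducible representation in which $\mu$ has a transcendental eigenvalue, a contradiction.
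\end{proof}

\begin{prop}\label{prop:uniscalar}
Let $L$ be a compactly generated uniscalar tdlc group that is CCR. Then $L$ has a compact open normal subgroup with virtually abelian quotient.
\end{prop}

\begin{proof}
By Thoma's theorem it suffices to find a compact open normal subgroup.

We first arrange that all compact normal subgroups are finite, by a degree argument as in \cite{CM11}. Let $U$ be a compact open subgroup and $S$ a compact, symmetric, $U$-bi-invariant generating set. Choose a compact normal subgroup $K_0$ minimizing the number of $(K_0\cap U)$-orbits on $S/U$, and enlarge it to the normal core of $K_0U$. If $K_1\geq K_0$ is compact and normal, then $K_1\cap U\subseteq K_0(K_1\cap xUx^{-1})$ for all $x\in S$. So $K_0(K_1\cap U)$ is normal, hence equal to $K_0$, and $K_1/K_0$ is finite. We replace $L$ by $L/K_0$.

Let $R$ be the intersection of the open subgroups of finite index. For $l\in L$, the group $L_l$ is open, and it has finite index by Theorem~\ref{thm:para}. Thus $\nub(l)=\overline{N_l}$ is a compact normal subgroup of $R$ with finitely many conjugates. These generate a compact normal subgroup of $L$. So $N_l$ is finite, hence trivial, and $l$ normalizes arbitrarily small compact open subgroups. Consequently
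\begin{equation}\label{eq:finite}
\text{conjugation by $l$ has finite orbits on the compact open subsets of $L_l$.}
\end{equation}

The group $L/R$ is compactly generated and residually discrete, so it has a compact open normal subgroup $K/R$ \cite[Cor.~4.1]{CM11}. By Thoma's theorem, $L/K$ is virtually abelian. Passing to a subgroup of finite index, we may assume that $L/K$ is free abelian, with a basis represented by elements $l_1,\dots,l_n$ such that $L_{l_i}=L$.

The kernel of the last coordinate $L\to\ZZ$ is generated by the $\langle l_n\rangle$-conjugates of a compact set, so it is compactly generated by \eqref{eq:finite}. Iterating, we see that $K$ is compactly generated. So is its cocompact subgroup $R$. Note also that an open subgroup containing $R$ and a positive power of each $l_i$ has finite index.

Let $U$ be a compact open subgroup of $L$ and $W=U\cap R$. Let $\Omega$ be a compact, symmetric, $W$-bi-invariant generating set of $R$ normalized by $U$. Let $Z$ be the open subgroup of elements normalizing both $W$ and $\Omega$. By \eqref{eq:finite}, every element of $L$ has a positive power in $Z$.

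The open subgroup $RZ$ acts vertex-transitively on the connected locally finite graph defined by $\Omega$ on $RZ/Z$. Every element has a power fixing the base vertex. By Lemma~\ref{lem:burnside}, the closure of the image of $RZ$ in the automorphism group is compact, so the graph is finite. Since $RZ$ has finite index in $L$, so does $Z$.

The kernel $Z_1$ of the conjugation action of $Z$ on $\Omega/W$ is open of finite index. So it contains $R$, and it centralizes $R/W$. Hence $R$ normalizes $U\cap Z_1$. So does a power of each $l_i$, by \eqref{eq:finite}. Therefore $U\cap Z_1$ has finitely many conjugates, and their intersection is compact, open and normal.
\end{proof}

\subsection{Minimal parabolic subgroups}

From now on, $G$ is a compactly generated tdlc group that is CCR.

\begin{prop}\label{prop:minimal}
There is $h\in G$ such that $L_h$ has a compact open normal subgroup with virtually abelian quotient.
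\end{prop}

The proof needs two lemmas. For a closed subgroup $R$, let $\delta_R\colon R\to\QQ_{>0}$ be the ratio of the modular functions of $R$ and $G$. The space $G/\ker\delta_R$ has an invariant measure $\nu$. We orient the ratio so that right translation by $p\in R$ multiplies $\nu$ by $\delta_R(p)$. We write $\asymp$ for equality up to uniformly bounded factors.

Let $h\in G$, let $U$ be tidy, and let $V=\ker\delta_{P_h}$. Set $\varphi_h(g)=\nu(UgV)$ and
$$Q_h=\{y\in G:\varphi_h(gy)\asymp\varphi_h(g)\text{ as $g$ ranges over $G$}\}.$$
This is a subgroup containing $P_h$. Changing $U$, or translating $\varphi_h$ on the left by elements of a compact set, only changes $\varphi_h$ by bounded factors. In particular $Q_h$ does not depend on $U$.

\begin{lem}\label{lem:Q}
We have $Q_h\cap U=U_+$. Hence $Q_h$ is closed and contains $P_h$ with finite index.
\end{lem}

\begin{proof}
Let $y\in Q_h\cap U$. Then $\varphi_h(h^{-n}yh^n)\asymp\varphi_h(h^{-n})\delta_{P_h}(h)^n=\varphi_h(1)$. By Lemma~\ref{lem:succ}(i), the sequence $\varphi_h(h^{-n}yh^n)$ is therefore eventually constant. So the orbits $O_n=Uh^{-n}yP_h/P_h$ satisfy $hO_n\subseteq O_{n-1}$ for large $n$.

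Since $G/P_h$ is compact, some orbit $O$ occurs infinitely often among the $O_n$, and $h^kO\subseteq O$ for some $k\geq1$. The closed set $O$ contains a point whose forward orbit converges to the base point, so $O=UP_h/P_h$. Thus $y\in h^nUP_h$ for infinitely many $n$, and $y\in P_h$.
\end{proof}

\begin{lem}\label{lem:descend}
Suppose that $P_h/\overline{N_h}$ is not uniscalar. Then there is $g\in P_h$ such that $P_g\cap P_h$ has finite index in $P_g$ and infinite index in $P_h$.
\end{lem}

\begin{proof}
Write $\bar L=P_h/\overline{N_h}$. Choose $l\in L_h$ whose parabolic subgroup in $\bar L$ is not open, and let $W\leq\bar L$ be tidy for $l$. Conjugation by $h$ has finite orbits on the compact open subsets of $\bar L$. Let $g=lh^n$, where $n$ is large and $h^n$ normalizes $W$ and $WlW$. Then $g^j\in Wl^jWh^{nj}$, so the index $[W:W\cap g^jWg^{-j}]$ is unbounded for $j\geq 0$. Hence the parabolic subgroup of $g$ in $\bar L$ is not open, and $P_g\cap P_h$ has infinite index in $P_h$.

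Let $U$ be tidy for $h$, let $o$ be the base point of $G/P_h$, and let $E_i=h^i(U\cap\overline{N_h})h^{-i}$. The elements $h^{-i}lh^i$ stay in a compact subset of $P_h$. So if $n$ is large enough, then for all $i\in\ZZ$ we have
$$gh^iUo\subseteq h^{i+1}Uo\qquad\text{and}\qquad g^{-1}E_ig\leq E_i .$$
The second inclusion gives $\overline{N_h}\leq P_g$. Since $P_g\cap L_h$ is cocompact in $L_h$, the group $P_g\cap P_h$ is cocompact in $G$.

By the first inclusion, an element $y$ fixes $o$ as soon as $g^{-j}yg^j\in UP_h$ for all large $j$. This applies to $N_g$, so $\nub(g)\leq P_h$. It then applies to $U'\cap P_g$, where $U'\subseteq UP_h$ is tidy for $g$. Thus $P_g\cap P_h$ is open and cocompact in $P_g$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:minimal}]
By Propositions~\ref{prop:levi} and~\ref{prop:uniscalar}, it suffices to find $h$ such that $P_h/\overline{N_h}$ is uniscalar. If there is none, repeated use of Lemma~\ref{lem:descend} gives an infinite sequence $h_1,h_2,\dots$. Write $Q_j=Q_{h_j}$, $\varphi_j=\varphi_{h_j}$, $\delta_j=\delta_{Q_j}$ and $R_j=Q_1\cap\dots\cap Q_j$. Then $R_j$ has finite index in $Q_j$, and $R_j/R_{j+1}$ is compact and infinite. Replacing $h_j$ by a power, we assume that $h_j\in R_j$.

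The element $h_{j+1}$ contracts a neighbourhood of the base point of $R_j/R_{j+1}$. So this space has no invariant probability measure, and, being compact, no relatively invariant one. This means that $\delta_{j+1}/\delta_j$ does not extend from $R_{j+1}$ to a continuous positive character of $R_j$. By induction, $\log\delta_1,\dots,\log\delta_j$ are linearly independent on $R_j$. Let $V_j\leq R_j$ be their common kernel. The quotient $\Lambda_j=R_j/V_j$ is a finitely generated free abelian group. Let $\mathcal M_j$ be the $(G\times\Lambda_j)$-module of locally constant, compactly supported, rational-valued functions on $G/V_j$.

\medskip
\noindent\emph{Claim. Every endomorphism $\Psi$ of $\mathcal M_j$ is given by an element of $\QQ[\Lambda_j]$.}
\medskip

Choose $U$ tidy for $h_j$ with $U_+\leq R_j$. By Lemma~\ref{lem:Q}, the setting of \S\ref{sec:transfer} applies to $h_j$ and $V_j$. Let $\varepsilon_n$ be the indicator function of $\theta^n(UV_j/V_j)$. These sets are orbits of subgroups of $U_-$, and they shrink to the base point. So the $U$-translates of the $\varepsilon_n$, $n\geq0$, span all functions supported in $UV_j/V_j$, and $\varepsilon_0$ generates $\mathcal M_j$.

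The function $\Psi\varepsilon_0$ is fixed by $D$, so its support $\Sigma$ satisfies $\theta(\Sigma)\subseteq\Sigma$ by Lemma~\ref{lem:succ}. Hence $\Psi$ maps every function supported in $UV_j/V_j$ to a function supported in $\Sigma$.

Let $yV_j$ be an accumulation point of the supports of the $\Psi\varepsilon_n$, and let $p\in R_j$. For large $n$, the conjugate of $\varepsilon_n$ by $p$ is supported in $UV_j/V_j$. Therefore $pyp^{-1}V_j\in\Sigma$. As $\Sigma$ is compact, for each $i\leq j$ we get
$$\varphi_i(py)\asymp\delta_i(p)\asymp\varphi_i(p)\qquad(p\in R_j).$$
Since $R_j$ is cocompact, this shows that $y\in Q_i$ for all $i\leq j$, that is, $y\in R_j$. So $\Psi\varepsilon_n$ is supported in $UR_j/V_j$ for large $n$. Averaging over $U$, the same holds for $\Psi\varepsilon_0$. Thus $\Psi\varepsilon_0\in\QQ[\Lambda_j]\varepsilon_0$, which proves the claim.

\medskip
Let $\rho_j$ be unitarily induced from a generic unitary character of $\Lambda_j$. Its space of smooth vectors is $\mathcal M_j\otimes_{\QQ[\Lambda_j]}\CC$, for some embedding $\QQ[\Lambda_j]\to\CC$. Let $\mathbf F$ be the fraction field of $\QQ[\Lambda_j]$. By the claim and clearing denominators, the cyclic $G$-module $\mathcal M_j\otimes\mathbf F$ has only scalar endomorphisms. This persists after extending scalars to $\CC$, so $\rho_j$ is irreducible.

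Now fix one compact open subgroup $U$, and let $\pp_j$ be the kernel of $\rho_j$ in $\HH(G,U)$. It is the annihilator of $\mathcal M_j$. Integration along the fibres maps $\mathcal M_{j+1}\otimes_\QQ\CC$ onto $\mathcal M_j\otimes_\QQ\CC$, so the ideals $\pp_j$ decrease. Apply Corollary~\ref{cor:PI} to their intersection. For large $j$ we have $\rho_j(y)\neq0$, hence $\rho_j(I_d)=0$ and
$$|U\backslash G/R_j|=\dim\rho_j^U\leq d .$$
So $R_j$ has a bounded number of orbits of edges in a fixed connected, locally finite, $G$-invariant graph on $G/U$. It is therefore generated by compact subgroups and a bounded number of further elements. This contradicts the existence of $j$ independent continuous homomorphisms $R_j\to\RR$.
\end{proof}

\section{Buildings}\label{sec:build}

\subsection{Roots}

Let $h$ be as in Proposition~\ref{prop:minimal}. Let $A$ be the set of elements of $L_h$ whose conjugacy class in $L_h$ is relatively compact. This is an open subgroup of finite index. Its periodic elements form a compact open subgroup $M$, and $A/M\cong\ZZ^r$. We replace $h$ by a power lying in $A$. By construction:
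\begin{quote}
$(\dagger)$\quad An element of $G$ whose conjugates under a finite index subgroup of $A$ form a relatively compact set belongs to $A$.
\end{quote}

Since $A$ is an extension of a compact group by a finitely generated abelian group, some compact open subgroup $U$ is tidy for all its elements \cite[\S4]{SW}. The group $M$ normalizes $U$, and $UM$ is again tidy, so we assume that $M\leq U$. Then $\bigcap_{a\in A}aUa^{-1}=M$ by $(\dagger)$.

We recall Willis' structure theorem in this situation \cite{W04}. There are a finite set $\Phi$ of surjective homomorphisms $\alpha\colon A\to\ZZ$, called \textbf{roots}, and compact groups $M<U_\alpha\leq U$, with the following properties.
\begin{itemize}
\item We have $aU_\alpha a^{-1}\geq U_\alpha$ if $\alpha(a)\geq0$, with equality exactly when $\alpha(a)=0$. Moreover $U_\alpha\leq P_a$ if and only if $\alpha(a)\geq0$.
\item There are integers $t_\alpha>1$ with $[aUa^{-1}:U\cap aUa^{-1}]=\prod_{\alpha(a)>0}t_\alpha^{\alpha(a)}$.
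\item Every intersection $E$ of groups $U\cap P_a$ is the product, in some order, of $M$ and the groups $U_\alpha$ it contains. It satisfies $E=(E\cap P_{b^{-1}})(E\cap P_b)$ for all $b\in A$.
\end{itemize}

The kernels of the roots cut $\mathfrak a=(A/M)\otimes\RR$ into open \textbf{chambers}, whose faces of codimension one are called \textbf{panels}. We say that $a\in A$ lies in a chamber or panel if its image does. Set $Z_\alpha=\bigcup_{a\in A}aU_\alpha a^{-1}$. For a chamber $C$ and $b\in C$, the group $U_C=U\cap P_b$ depends only on $C$. Set
$$V_C=\bigcup_{a\in A}aU_Ca^{-1}=N_bM,\qquad B_C=AV_C .$$
Finally let $H_\alpha=\langle A,U_\alpha,U_{-\alpha}\rangle$, where for the moment $U_{-\alpha}=M$ if $-\alpha\notin\Phi$.

\begin{lem}\label{lem:roots}
\begin{enumerate}[label=(\roman*)]
\item Each $B_C$ is cocompact in $G$, the groups $AZ_{\pm\alpha}$ are cocompact in $H_\alpha$, and $\Phi=-\Phi$.
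\item Let $a$ lie in a panel of $C$, and let $\alpha$ be the root vanishing at $a$ and positive on $C$. Then $H_\alpha\leq L_a$ and $B_C=N_aAZ_\alpha$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $b\in C$. The element $h$ normalizes the open subgroup $M=U\cap L_b$ of $L_b$. By Theorem~\ref{thm:para} in $L_b$, the group $L_h\cap L_b$ has finite index in $L_b$, and hence so does $A$. Thus $B_C$ has finite index in $P_b$, and is cocompact.

Let $a$ lie in a panel contained in $\ker\alpha$. Then $U\cap L_a=U_{-\alpha}U_\alpha$, so $H_\alpha$ is a compactly generated open subgroup of $L_a$. Its parabolic subgroups are therefore cocompact. If $\alpha>0$ on $C$, then $B_C\cap L_a=AZ_\alpha$, and this group has finite index in $P_b\cap H_\alpha$. The same applies to $-\alpha$. Since $Z_\alpha/M$ is not compact, $A$ is not cocompact in $H_\alpha$, so $-\alpha\in\Phi$. This proves (i).

In (ii) we have $B_C\leq P_a$, so $B_C=(N_a\cap B_C)AZ_\alpha$. From $U\cap P_a=U_{-\alpha}U_C$ we get $N_a\subseteq U_{-\alpha}V_C$. The group $A$ normalizes $N_a$ and $V_C$, and the $A$-conjugates of $U_{-\alpha}$ shrink to $M$. Hence $N_a\leq V_C$.
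\end{proof}

\begin{lem}\label{lem:rankone}
The group $H_\alpha$ acts continuously on a thick locally finite tree, with vertex stabilizers commensurable with $K=(\ker\alpha)U_{-\alpha}U_\alpha$. It is $2$-transitive on the ends, and $AZ_{\alpha}$ and $AZ_{-\alpha}$ are the stabilizers of two ends. An element $n_\alpha$ exchanging these ends normalizes $A$, and acts on $\mathfrak a$ as a reflection in $\ker\alpha$.
\end{lem}

\begin{proof}
Choose $t\in A$ with $\alpha(t)=1$. Let $\Gamma$ be the graph on $H_\alpha/K$ with edges $\{gK,gtK\}$. It is connected and locally finite. The group $AZ_\alpha$ is an ascending HNN extension of $AZ_\alpha\cap K=(\ker\alpha)U_\alpha$, and its Bass--Serre tree embeds equivariantly in $\Gamma$. The embedding is a quasi-isometry, since $AZ_\alpha$ has finitely many orbits in $\Gamma$.

Let $\xi_\pm$ be the limit of $t^{\pm n}K$ in the space of ends of $\Gamma$. Then $AZ_\alpha$ fixes $\xi_+$ and is transitive on the other ends, and its stabilizer of $\xi_-$ is $A$. The same holds with the signs exchanged. So $H_\alpha$ is $2$-transitive on the ends.

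The subgroup of $K$ fixing $\xi_+$ and $\xi_-$ is $\ker\alpha$. The stabilizer of the pair $\{\xi_+,\xi_-\}$ keeps the base vertex within bounded distance of its $A$-orbit. So this stabilizer contains $A$ with finite index, and it normalizes $A$ by $(\dagger)$. It acts on $\mathfrak a$ through a finite group. It fixes the hyperplane $\ker\alpha$ pointwise, because $H_\alpha\leq L_a$ for all $a\in\ker\alpha$. An element exchanging the two ends thus acts as a reflection. An element fixing both acts trivially, and lies in $A$ by $(\dagger)$. Hence the stabilizer of $\xi_\pm$ is $AZ_{\pm\alpha}$.

By \cite[Th.~1]{MSW}, a cobounded quasi-action on a bushy tree of bounded valence is quasi-conjugate to an isometric action on such a tree. We apply this to the action on $\Gamma$, pass to the minimal subtree, and erase the vertices of degree two. The open subgroup $K$ has bounded orbits, so it fixes a point. By minimality, the action is continuous. The vertex stabilizers have finite orbits in $\Gamma$, so they are commensurable with $K$.
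\end{proof}

\subsection{The spherical building}

We refer to \cite{AB} for buildings and BN-pairs. The use of contraction groups to obtain the Moufang property is inspired by \cite{CM15}.

Fix a chamber $C$, and write $B=B_C$ and $V=V_C$. The normalizer $N_G(A)$ acts on $\mathfrak a$, with kernel $A$ by $(\dagger)$. It permutes the roots, by the index formula above, and it permutes the groups $V_{C'}$ and $Z_\alpha$ accordingly. The stabilizer of $C$ normalizes $B$.

The group $N_G(B)/B$ is compact. It is also discrete, since an element of $C$ contracts a neighbourhood of the base point of $G/B$. As $N_G(A)\cap B=A$, we conclude that $N_G(A)/A$ is finite. Hence the elements $n_\alpha$ generate a finite reflection group $W$ of $\mathfrak a$, which is simply transitive on the chambers. Let $N$ be its preimage in $N_G(A)$, and let $G^\circ=\langle B,N\rangle$. This group is generated by $A$ and the groups $Z_\alpha$. It contains $U$ and $B$, so it is open of finite index.

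\begin{prop}\label{prop:BN}
The pair $(B,N)$ is a BN-pair of $G^\circ$ with Weyl group $W$. Each irreducible factor of rank at least $2$ of the associated building $\Delta$ is Moufang, and its root groups are induced by subgroups of $G^\circ$.
\end{prop}

\begin{proof}
Let $\alpha$ be a simple root, $n=n_\alpha$ and $w\in N$. By Lemma~\ref{lem:roots}(ii), we have $nBw\subseteq BnZ_\alpha w$. If $w^{-1}\alpha$ is positive on $C$, then $Z_\alpha w\subseteq wB$, so $nBw\subseteq BnwB$. Otherwise $Z_\alpha nw\subseteq nwB$. By Lemma~\ref{lem:rankone} we have $nZ_\alpha n^{-1}\subseteq B\cup BnZ_\alpha$, and therefore $nBw\subseteq BnwB\cup BwB$. Moreover $nBn^{-1}\neq B$. This proves the first assertion.

Let now $\alpha$ be any root. Choose one element $a\in A$ in each chamber and each panel on which $\alpha>0$. Let $Z_\alpha^\dagger$ be the intersection of the finitely many groups $Z_\alpha\cap\overline{N_a}$. Each of them is normalized by $A$, and is normal and cocompact in $Z_\alpha=(Z_\alpha\cap N_a)M$. So the same holds for $Z_\alpha^\dagger$. Hence $Z_\alpha=Z_\alpha^\dagger\, cU_\alpha c^{-1}$ for some $c\in A$, and then for all $c\in A$ by conjugation. It follows that $Z_\alpha=Z_\alpha^\dagger M$.

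If $a$ lies in a panel contained in $\ker\beta$, then $N_a$ fixes a chamber of $\Delta$ containing that panel. It is normalized by $H_\beta$, so it fixes all such chambers. Thus $Z_\alpha^\dagger$ fixes every chamber having a panel in the interior of the half-apartment defined by $\alpha$. By Lemma~\ref{lem:rankone}, it is transitive on the chambers that contain a given boundary panel and lie outside the half-apartment. This is the Moufang condition.
\end{proof}

Let $\Delta_1,\dots,\Delta_n$ be the irreducible factors of $\Delta$. On a factor to which $\alpha$ does not belong, $Z_\alpha^\dagger$ fixes an apartment and all chambers adjacent to it. By Tits' rigidity theorem, it acts trivially on that factor.

\subsection{The proof of Theorem \ref{thm:main}}

\begin{lem}\label{lem:factors}
For each $i$, the group $G^\circ$ acts continuously on a space $X_i$ as in Theorem~\ref{thm:main}, whose building at infinity is $\Delta_i$.
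\end{lem}

\begin{proof}
Suppose that $\Delta_i$ has rank one, with roots $\pm\alpha$. Then $G^\circ$ and $H_\alpha$ induce the same group on $\Delta_i$, and we take the tree of Lemma~\ref{lem:rankone}.

Otherwise $\Delta_i$ is an infinite irreducible Moufang building of rank at least $2$. It is a compact totally disconnected building, since $G^\circ/B$ is compact. By \cite{GKVW}, it is the building at infinity of a locally finite Bruhat--Tits building $X_i$. Such a building comes from a simple algebraic group over a local field, and every automorphism of $\Delta_i$ extends uniquely to $X_i$ \cite[Ch.~26--28]{Wei}. It remains to check continuity.

The group $A$ acts by translations on an apartment $\mathbb A_i$ of $X_i$. The group $M$ acts trivially on it, since a compact group has no non-trivial homomorphism to $\ZZ$ \cite{Dud}. Let $\alpha$ be a root of $\Delta_i$. An element $u\in Z_\alpha\setminus M$ fixes a half-apartment of $\mathbb A_i$. It lies in a double coset $Z_{-\alpha}n'Z_{-\alpha}$ with $n'\in n_\alpha A$, and $n'$ acts on $\mathbb A_i$ as the reflection in the boundary of this half-apartment. These double cosets are open in $H_\alpha$, so the half-apartment is a locally constant function of $u$. Hence an open subgroup of $Z_\alpha$ fixes a point.

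It follows that every $U_\alpha$ has bounded orbits in $X_i$. So does their product $U$, which thus fixes a point. The points with open stabilizer now form a non-empty convex invariant set. Since $G^\circ$ is transitive on apartments and induces all root groups, this set is the whole of $X_i$.
\end{proof}

\begin{lem}\label{lem:char}
The $W$-invariant projection $\chi\colon A\to\mathfrak a^W$ extends to a continuous homomorphism $G^\circ\to\mathfrak a^W$.
\end{lem}

\begin{proof}
The map $\chi$ extends to $B$, trivially on $V$. Being $W$-invariant, it extends uniquely to $N$.

Let $\alpha$ be a simple root, and let $K$ be as in Lemma~\ref{lem:rankone}. The restriction of $\chi$ to $\ker\alpha$ extends to $K$, trivially on $U_{-\alpha}U_\alpha$. Since $H_\alpha\leq L_a$ for all $a\in\ker\alpha$, this homomorphism agrees with each of its $H_\alpha$-conjugates on their common domain. It therefore determines compatible homomorphisms on all vertex and edge stabilizers of the tree. By Bass--Serre theory, it extends to $H_\alpha$. On $A$, the extension is $n_\alpha$-invariant and agrees with $\chi$ on $\ker\alpha$, so it equals $\chi$.

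With $a$ as in Lemma~\ref{lem:roots}(ii), we extend it further to $B\cup Bn_\alpha B=N_aH_\alpha$, trivially on $N_a$. This is possible because $N_a\cap H_\alpha$ is relatively compact. By a theorem of Tits \cite[II.1.7]{Ser}, the group $G^\circ$ is the sum of $N$ and the groups $B\cup Bn_\alpha B$, amalgamated along their intersections. So $\chi$ extends to $G^\circ$. The extension is trivial on every $U_\alpha$, hence on $U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By the last two lemmas, $G^\circ$ acts continuously on $X=\mathfrak a^W\times X_1\times\dots\times X_n$. The group $A$ acts through a discrete group of translations on an apartment $\mathbb A$ of $X$, which has dimension $r$.

If $a\in A$ acts trivially on $\mathbb A$, then its powers act equicontinuously on the space $G^\circ/B$ of chambers at infinity. By Lemma~\ref{lem:rankone}, all roots vanish at $a$. Since also $\chi(a)=0$, we get $a\in M$. So $A/M$ acts on $\mathbb A$ as a lattice. The translates of $\mathbb A$ under $G^\circ$ cover $X$, so the action is cocompact.

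For properness it suffices to consider the cocompact subgroup $B=AV$. The retraction onto $\mathbb A$ from the chamber at infinity $C$ is $V$-invariant and $A$-equivariant. So it suffices to show that the stabilizer $V_x$ of a point $x\in\mathbb A$ is compact. Its image is relatively compact in the group of isometries fixing $C$. Hence its orbits are relatively compact in the space of chambers opposite to $C$. That space is $V/M$, so $V_x$ is compact.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:simple}]
The groups in (i) are CCR by \cite{HC,Ber}, and those in (ii) by \cite[Th.~A]{HM}. Conversely, let $G$ be CCR. If $G$ is connected, it is a simple Lie group and (i) holds. Otherwise it is totally disconnected, and we apply the above construction.

By simplicity, $G=G^\circ$ and the Euclidean factor is trivial. Since $G$ is not compact, we have $n\geq1$. Each $Z_\alpha^\dagger$ acts non-trivially on exactly one factor, so $n=1$. Thus $G$ is a closed subgroup of $\Aut(X_1)$. If $X_1$ is a tree, then (ii) holds. Otherwise, the root groups generate a closed normal subgroup of $G$ of the form described in (i), and this subgroup equals $G$.
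\end{proof}

\end{document}
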